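\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Av}{\mathop{\mathrm{Av}}}
\newcommand{\SL}{\mathrm{SL}}

\newcounter{blk}[section]
\renewcommand{\theblk}{\arabic{section}.\arabic{blk}}
\newcommand{\block}{\par\bigskip\refstepcounter{blk}\noindent\theblk.\ }
\newcommand{\para}{\par\bigskip}
\newcommand{\stat}[2]{\par\medskip\textbf{#1 : }{\itshape #2}\par\medskip}
\newenvironment{Dem}{\par\smallskip\textbf{Proof : }\par}{\ $\square$\par}

\begin{document}

\title{The cohomology of a Bernoulli equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a countable group with a normal subgroup which is a direct product of $m$ non-amenable groups, and let $R$ be the orbit equivalence relation of a Bernoulli shift of $\Gamma$. We prove that $H^q(R,A)=H^q(\Gamma,A)$ for all $q<m$ and all second countable locally compact abelian groups $A$, and that this range is optimal. This extends the abelian case of Popa's cocycle superrigidity for such groups to higher degrees, and solves the problem of computing $H^2(R,\T)$ for an ergodic relation which is not treeable. As examples, we obtain a relation with property (T) and $H^1(R,\T)=H^2(R,\T)=0$, we show that $H^2(R,\T)=\Z/2$ for the Bernoulli shifts of $\SL_N(\Z)$ when $N\geqslant 18$, and we realize the cohomology of any countable connected complex as that of an ergodic relation.
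\end{abstract}

\tableofcontents

\section{Introduction}

The cohomology of groups and the cohomology of measured equivalence relations are defined by the same formulas, but they are not equally accessible. The first can often be read off a finite complex. In the second, introduced by Feldman and Moore \cite{FM}, cochains are arbitrary measurable functions and the coboundaries need not form a closed subgroup. The group $H^2(R,\T)$ is of particular interest, because it parametrizes the Cartan inclusions of von Neumann algebras whose equivalence relation is $R$. When $R$ comes from a free action of a group $\Gamma$, the two theories are related by a comparison map
\[ H^q(\Gamma,A)\longrightarrow H^q(R,A). \]

\para In degree one this map is well understood for Bernoulli shifts. It is bijective for $A=\T$ when $\Gamma$ is an infinite Kazhdan group \cite{PS,Popa07}, and when $\Gamma$ is the product of a non-amenable group and an infinite group \cite{Popa08}. Much less is known in degree two. The group $H^2(R,\T)$ vanishes when $R$ is treeable (see \cite{Kida}), and there are various ways of producing non-zero classes (see \cite{Popa21}). Popa asked whether the comparison map remains bijective in degree two for Bernoulli shifts of Kazhdan groups. Jiang \cite{Jiang}, to whom we refer for this question, showed that it does not always, the group $H^2(\Gamma,\Z\Gamma)$ being an obstruction. This left open the problem of finding a Kazhdan group for which the answer is positive, and the more basic problem of computing $H^2(R,\T)$ for some ergodic probability measure preserving relation which is not treeable. We know of no earlier computation of this kind.

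\para We solve both problems, by a theorem which holds in all degrees. Suppose that $\Gamma$ has a normal subgroup which is a direct product of $m$ non-amenable groups. Then for every Bernoulli shift of $\Gamma$, and every second countable locally compact abelian group $A$, the comparison map is bijective for $q<m$ and injective for $q=m$ (theorem \ref{main}). For a product of $m$ free groups of rank three it is not surjective in degree $m$ (see \ref{sharp}). Through actions on complexes, the result passes to groups which are not close to being products, such as $\SL_N(\Z)$.

\para The argument can be phrased in the language of Henry \cite{Henry}, who identifies the sheaves of modules on a suitable topos with the modules over a convolution algebra, and then completes this algebra for various norms. Once the sheaf of measurable $A$-valued functions is regarded as a module, a cocycle can be corrected locally, by matrices over the convolution algebra cut down by idempotents. When no correction of this kind helps, the \emph{absolute value} of the cocycle satisfies linear inequalities, whose coefficients are positive elements of the real convolution algebra. These inequalities can be studied in the completions, although $A$ is not a vector space. They show that every cohomology class of degree $q<m$ has a representative $c$ with
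\[ \Vert c\Vert_4\leqslant K\Vert c\Vert_1 . \]
It follows that small cocycles are cohomologous to constants. A deformation of the Bernoulli shift then removes the smallness assumption.

\para Several ingredients come from elsewhere. The combination of a deformation with a spectral gap is Popa's strategy in degree one \cite{Popa07,Popa08}. The use of locally minimal cochains is due to Kaufman, Kazhdan and Lubotzky \cite{KKL} and to Evra and Kaufman \cite{EK}, and averaging over cone points is an idea of Gromov \cite{Gromov}. Finite cubical complexes built from commuting permutations, and their expansion, are studied by Dinur, Lin and Vidick \cite{DLV}. High-dimensional expansion was applied to cohomology with measurable coefficients by Gohla and Thom \cite{GT}. The permanence properties in \ref{perm} are familiar from $\ell^2$-cohomology \cite{BFS}.

\para Section \ref{S2} introduces the modules we work with and contains the homological reductions. Section \ref{S3} proves the inequality above. Section \ref{S4} contains the main theorem, and section \ref{S5} is devoted to examples.

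\para We end with some conventions. Groups which act are countable, probability spaces are standard, actions preserve the measure, and null sets are neglected. A \emph{Bernoulli shift} of $\Gamma$ is a space $X=X_0^\Gamma$ with a product measure and the action $(\gamma x)_h=x_{\gamma^{-1}h}$. The base $X_0$ may have atoms, and it is allowed to be a point unless the shift is called non-trivial. Finite products of Bernoulli shifts are Bernoulli shifts, and the restriction of a Bernoulli shift to a subgroup is a Bernoulli shift. A non-trivial Bernoulli shift of an infinite group is free and ergodic.

A \emph{coefficient group} is a second countable locally compact abelian group, written additively and with trivial action. We put $\T=\R/\Z$. Finite sets carry the uniform probability, and $\Av$ denotes an average. Complexes are zero in negative degrees.

\section{Sheaves of measurable functions and their cohomology}
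\label{S2}

\block Let $\Gamma$ act on a probability space $X$ and let $A$ be a coefficient group. We write $L(X,A)$ for the $\Gamma$-module of measurable maps $X\to A$, with $(\gamma f)(x)=f(\gamma^{-1}x)$, and
\[ W(X,A)=L(X,A)/A \]
for its quotient by the constants. If the action is free and $R$ is its orbit relation, the cochains of \cite{FM} are the same as the cochains of $\Gamma$ with values in $L(X,A)$. Thus
\[ H^q(R,A)=H^q(\Gamma,L(X,A)), \]
and the comparison map is induced by the inclusion of the constants.

\block Here is the relation with \cite{Henry}. Let $\widehat X$ be the Stone space of the measure algebra of $X$, and let $S$ be the ring of simple integer valued functions on $X$. The convolution algebra of the topos of $\Gamma$-equivariant sheaves on $\widehat X$ is the crossed product $\Ccal=S\rtimes\Gamma$. Abelian sheaves on this topos are equivalent to $\Ccal$-modules (\cite[sections 4 and 5]{Henry}; for groupoids of this kind the result is due to Steinberg \cite{Steinberg}). The sheaf $U\mapsto L(U,A)$ corresponds to the module $L(X,A)$. Since $\Ccal$ is flat over $\Z\Gamma$, its cohomology is
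\[ \mathrm{Ext}^q_{\Ccal}(S,L(X,A))=H^q(\Gamma,L(X,A)). \]
The coboundaries and the local corrections of section \ref{S3} are matrices over $\Ccal$. They will be written out explicitly, so no topos theory is needed to check the proofs.

\block\label{defrigid}
\stat{Definition}{A group $\Gamma$ is \emph{$n$-rigid} if $H^q(\Gamma,W(X,A))=0$ for all $q\leqslant n$, all Bernoulli shifts $X$ of $\Gamma$ and all coefficient groups $A$.}

By the long exact sequence, the map $H^q(\Gamma,A)\to H^q(\Gamma,L(X,A))$ is then bijective for $q\leqslant n$ and injective for $q=n+1$.

\block\label{coef} In this paragraph and the next, a group $G$ acts on the $\Gamma$-spaces through a fixed homomorphism $G\to\Gamma$.

\stat{Lemma}{Fix $X$ and $n$. If $H^q(G,W(X,A))=0$ for all $q\leqslant n$ when $A$ is countable and when $A=\T$, then the same holds for every coefficient group.}

\begin{Dem}
Quotient maps of coefficient groups have Borel sections, so $L(X,-)$ and $W(X,-)$ preserve short exact sequences. The class of groups $A$ for which the vanishing holds is therefore closed under extensions and under kernels of surjections. It contains $\R$, which is an extension of $\T$ by $\Z$. It contains $\T^I$ for countable $I$, since $W(X,-)$ and cohomology commute with countable products. By Pontryagin duality, a compact coefficient group is the kernel of a surjection $\T^I\to\T^J$. Finally, every coefficient group has an open subgroup which is the product of some $\R^k$ and a compact group, and the quotient is countable.
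\end{Dem}

\block\label{descent} We fix $A$ and omit it from the notation.

\stat{Lemma}{Assume that $H^j(G,W(Y))=0$ for all $j<q$ and all Bernoulli shifts $Y$ of $\Gamma$. Let $X$ and $Z$ be Bernoulli shifts. Then:
\begin{enumerate}
\item the map $H^q(G,W(X))\to H^q(G,W(X\times Z))$ is injective;
\item the map $p_1^*-p_2^*:H^q(G,W(X))\to H^q(G,W(X\times X))$ is injective, where $p_1,p_2$ are the projections.
\end{enumerate}}

\begin{Dem}
Let $0\to M_0\to M_1\to\cdots$ be an exact sequence of $G$-modules with $H^j(G,M_k)=0$ for all $k$ and all $j<q$. We claim that $H^q(G,M_0)\to H^q(G,M_1)$ is injective. Let $N_k$ be the image of $M_k\to M_{k+1}$, so that $N_0\simeq M_0$ and the sequences
\[ 0\to N_k\to M_{k+1}\to N_{k+1}\to0 \]
are exact. For $j<q$, the group $H^j(G,N_k)$ is a quotient of $H^{j-1}(G,N_{k+1})$, so it is zero by induction on $j$. In particular $H^{q-1}(G,N_1)=0$, which gives the claim.

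Now consider the complex $0\to L(X)\to L(X\times Z)\to L(X\times Z^2)\to\cdots$ with differential
\[ \partial f(x,z_0,\dots,z_k)=\sum_{i=0}^k(-1)^if(x,z_0,\dots,\widehat{z_i},\dots,z_k). \]
It is exact. Indeed the first map is injective, and if $k\geqslant1$ and $\partial f=0$, then by Fubini's theorem $f=\partial\big(f(\cdot,z_0,\cdot)\big)$ for almost every $z_0$. The constants form an exact subcomplex. Hence
\[ 0\to W(X)\to W(X\times Z)\to W(X\times Z^2)\to\cdots \]
is exact, and the claim gives the first assertion. Replacing $(X,Z)$ by $(\mathrm{point},X)$, and noting that $W(\mathrm{point})=0$, we get an exact sequence $0\to W(X)\to W(X^2)\to\cdots$, and the claim gives the second assertion.
\end{Dem}

\block\label{perm}
\stat{Proposition}{A group $\Gamma$ is $n$-rigid in each of the following cases:
\begin{enumerate}
\item $\Gamma$ has an $n$-rigid normal subgroup;
\item $n\geqslant1$ and $\Gamma$ acts on an $(n-1)$-connected CW complex $Y$ in such a way that the stabilizer of each cell fixes it pointwise, and the stabilizer of each $p$-cell is $(n-p)$-rigid for $p\leqslant n$.
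\end{enumerate}}

\begin{Dem}
Put $W=W(X,A)$, and recall that $X$ is a Bernoulli shift of each subgroup. The first case follows from the Hochschild--Serre spectral sequence. For the second we use the two spectral sequences which converge to the equivariant cohomology $H^*_\Gamma(Y,W)$, see \cite[VII.7]{Brown}. One has $E_2^{p,q}=H^p(\Gamma,H^q(Y,W))$, and it shows that $H^k(\Gamma,W)$ injects into $H^k_\Gamma(Y,W)$ for $k\leqslant n$. The other has $E_1^{p,q}=\prod_\sigma H^q(\Gamma_\sigma,W)$, with $\sigma$ running over the orbits of $p$-cells, and these terms vanish for $p+q\leqslant n$.
\end{Dem}

\block\label{free} The last reduction allows us to work with free groups.

\stat{Lemma}{Let $F_i\to\Gamma_i$ be homomorphisms, for $1\leqslant i\leqslant m$, and let $M$ be a module over $\Gamma_1\times\dots\times\Gamma_m$. Assume that $H^q(\prod_{i\in I}F_i,M)=0$ for all $I\subset\{1,\dots,m\}$ and all $q<|I|$. Then $H^q(\Gamma_1\times\dots\times\Gamma_m,M)=0$ for $q<m$.}

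\begin{Dem}
For $I'\subset I$ put $G(I,I')=\prod_{i\in I'}\Gamma_i\times\prod_{i\in I\setminus I'}F_i$. We prove that $H^q(G(I,I'),M)=0$ for $q<|I|$, by induction on $|I'|$. The case $I'=\emptyset$ is the assumption. Otherwise choose $i\in I'$, and put $\Lambda=G(I\setminus\{i\},I'\setminus\{i\})$ and $k=|I|-1$. By induction $H^q(\Lambda,M)=0$ for $q<k$. So for $Q=F_i$ and for $Q=\Gamma_i$, the Hochschild--Serre spectral sequence gives $H^q(Q\times\Lambda,M)=0$ for $q<k$, and
\[ H^k(Q\times\Lambda,M)=H^k(\Lambda,M)^Q . \]
For $Q=F_i$ this group is zero by induction. An element fixed by $\Gamma_i$ is fixed by $F_i$, so it is zero for $Q=\Gamma_i$ too.
\end{Dem}

\section{Cubical cochains and the regularity of cocycles}
\label{S3}

\block\label{cplx} We fix a group $\Gamma$ and pairwise commuting subgroups $\Gamma_1,\dots,\Gamma_m$, with $m\geqslant 1$. For each $i$ we fix a non-empty finite set $D_i$ of \emph{labels} and a family $(g_{i,a})_{a\in D_i}$ of elements of $\Gamma_i$. For $J\subset\{1,\dots,m\}$ we write
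\[ D_J=\prod_{j\in J}D_j,\qquad \varepsilon(i,J)=(-1)^{|\{j\in J:\ j<i\}|}. \]
If $a\in D_J$ and $j\in J$, then $a\setminus j$ is obtained by forgetting the label $a_j$.

A \emph{type} is a word $\theta\in\{0,1,*\}^m$. We let $S(\theta)$ be the set of positions of the stars and $N(\theta)$ its complement, and put $\dim\theta=|S(\theta)|$. The type $\theta[i\to e]$ is obtained by replacing the $i$-th letter by $e$. For a $\Gamma$-module $M$ we define
\[ C^q(M)=\bigoplus_{\dim\theta=q}M^{D_{S(\theta)}},\qquad d=d_1+\dots+d_m, \]
where $(d_ic)_\theta=0$ if $i\notin S(\theta)$, and otherwise
\[ (d_ic)_\theta(a)=\varepsilon(i,S(\theta))\Big(g_{i,a_i}^{-1}\,c_{\theta[i\to1]}(a\setminus i)-c_{\theta[i\to0]}(a\setminus i)\Big). \]

Let $\Theta_i$ be the graph with two vertices $0,1$ joined by one edge for each label in $D_i$, and let $F_i$ be its fundamental group. Then $C^*(M)$ is the cellular cochain complex of $\Theta_1\times\dots\times\Theta_m$, with coefficients in the local system with fibre $M$ whose transport along an edge $a\in D_i$ is $g_{i,a}^{-1}$. This product is aspherical. Hence, naturally in $M$,
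\[ H^q(C^*(M))=H^q(G,M),\qquad G=F_1\times\dots\times F_m, \]
where $G$ acts through the monodromy homomorphisms $F_i\to\Gamma_i$.

\block\label{expanding}
\stat{Definition}{The families $(g_{i,a})$ are \emph{expanding} if, for each $i$, the element $\Av_{a}g_{i,a}$ has norm at most $\lambda_m=2^{-2m-5}m^{-2}$ as an operator on $\ell^2(\Gamma)$.}

Given a $\Gamma$-space $X$, let $E$ denote integration over $X$, and put
\[ P_if(x)=\Av_af(g_{i,a}x),\qquad P_i^*f(x)=\Av_af(g_{i,a}^{-1}x). \]

\stat{Lemma}{If all the $\Gamma_i$ are non-amenable, expanding families exist. If the families are expanding and $X$ is a Bernoulli shift of $\Gamma$, then $P_i-E$ and $P_i^*-E$ have norm at most $\lambda_m$ on $L^2(X)$, and at most $2^{-m-2}/m$ on $L^4(X)$.}

\begin{Dem}
By Kesten's theorem \cite{Kesten}, a non-amenable group $\Gamma_i$ has a finite symmetric subset $\Sigma$ whose average has norm less than $1$ on $\ell^2(\Gamma_i)$, hence on $\ell^2(\Gamma)$. Take $D_i=\Sigma^r$ with $r$ large, and let $g_{i,a}$ be the product of the entries of $a$.

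The bound on $L^2(X)$ is classical, and we recall the argument. The space of functions of mean zero is the orthogonal sum of the spaces $H_F$, for $F\subset\Gamma$ finite and non-empty, where $H_F$ consists of the functions of the coordinates in $F$ which have mean zero in each of these coordinates. One has $\gamma H_F=H_{\gamma F}$. To $f=\sum f_F$ associate the function
\[ \tilde f(h)=\Big(\sum_{F\ni h}\Vert f_F\Vert^2/|F|\Big)^{1/2} \]
in $\ell^2(\Gamma)$. It has the same norm as $f$, and the Cauchy--Schwarz inequality gives $|\langle\gamma f,f'\rangle|\leqslant\langle\gamma\tilde f,\tilde f'\rangle$. Averaging over $\gamma$ proves the bound.

The two operators have norm at most $2$ on $L^\infty(X)$. By the Riesz--Thorin theorem their norm on $L^4(X)$ is at most $\sqrt{2\lambda_m}=2^{-m-2}/m$.
\end{Dem}

\block\label{setting} From here until \ref{small}, the families are expanding, $X$ is a Bernoulli shift of $\Gamma$, and $q<m$. The group $A$ is either countable or equal to $\T$. For $\alpha\in A$ we define $|\alpha|$ as follows: in the countable case $|0|=0$ and $|\alpha|=1$ otherwise, and for $\T$ it is the distance to the nearest integer. This function is symmetric, subadditive and bounded by $1$. The letter $K$ denotes constants which depend only on $m$ and the sets $D_i$, and which may change from line to line.

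A \emph{cell} of type $\theta$ is a point of the probability space $\Omega_\theta=X\times D_{S(\theta)}$. For $i\in S(\theta)$, the face maps $\partial_i^e:\Omega_\theta\to\Omega_{\theta[i\to e]}$ are
\[ \partial_i^0(x,a)=(x,a\setminus i),\qquad \partial_i^1(x,a)=(g_{i,a_i}x,a\setminus i). \]
They preserve the measures. An element of $C^q=C^q(L(X,A))$ is a measurable $A$-valued function on the cells of dimension $q$, and for a cell $\sigma$ of type $\theta$,
\[ dc(\sigma)=\sum_{i\in S(\theta)}\varepsilon(i,S(\theta))\big(c(\partial^1_i\sigma)-c(\partial^0_i\sigma)\big). \]
A cochain is called \emph{constant} if it does not depend on $x$. It may depend on the type and the labels. We put
\[ \Vert c\Vert_p=\Big(\sum_{\dim\theta=q}\int_{\Omega_\theta}|c|^p\Big)^{1/p}, \]
and use the same notation, with the usual absolute value, for real cochains. Each group of cochains is complete for the distance $\Vert c-c'\Vert_1$, and $\Vert dc\Vert_p\leqslant K\Vert c\Vert_p$.

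\block\label{local} Fix a type $\theta$, and write $S=S(\theta)$ and $N=N(\theta)$. Let $\tau=(x,b)\in\Omega_\theta$. For $J\subset N$ and $a\in D_J$, there is exactly one cell $\tau_a$ obtained by extending $\tau$ in the directions $J$ with the labels $a$. Its type is $\theta$ with stars added on $J$, and
\[ \tau_a=\Big(\prod_{j\in J,\ \theta_j=1}g_{j,a_j}^{-1}\ x,\ (b,a)\Big). \]
The map $(\tau,a)\mapsto\tau_a$ is a measure preserving bijection from $\Omega_\theta\times D_J$ onto the cells of that type. The types which arise in this way are said to be \emph{above} $\theta$.

For $j\in N$ and $t\in D_j$, let $\tau^{j,t}$ be the cell of type $\theta[j\to1-\theta_j]$ equal to $(g_{j,t}x,b)$ if $\theta_j=0$, and to $(g_{j,t}^{-1}x,b)$ if $\theta_j=1$. Because the $\Gamma_i$ commute, the faces of $\tau_a$ are, for $j\in J$, $i\in S$ and $e\in\{0,1\}$,
\begin{equation}\label{faces}
\partial_j^{\theta_j}(\tau_a)=\tau_{a\setminus j},\qquad
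\partial_i^e(\tau_a)=(\partial^e_i\tau)_a,\qquad
\partial_j^{1-\theta_j}(\tau_a)=(\tau^{j,a_j})_{a\setminus j}.
\end{equation}
Only the faces of the first kind have a type above $\theta$.

The \emph{local complex} of $\theta$ is
\[ \Kcal^k=\bigoplus_{J\subset N,\ |J|=k}A^{D_J},\qquad \Vert f\Vert=\sum_J\ \Av_{a\in D_J}|f(a)|, \]
with the differential $\delta=\sum_{j\in N}\delta_j$ given by the faces of the first kind. Explicitly, for $a\in D_J$,
\[ \delta_jf(a)=\kappa_j\,\varepsilon(j,J)\,f(a\setminus j)\ \text{ if }j\in J,\qquad \delta_jf(a)=0\ \text{ otherwise}, \]
where $\kappa_j=(2\theta_j-1)\varepsilon(j,S)$.

A cochain $c\in C^q$ has a restriction $c_\tau\in\Kcal^{q-\dim\theta}$, defined by $c_\tau(a)=c(\tau_a)$. We will use two consequences of the above. First, the contribution to $\Vert c\Vert_1$ of the types above $\theta$ is $\int_{\Omega_\theta}\Vert c_\tau\Vert\,d\tau$. Second, if a cochain $b$ is supported on the types above $\theta$, then so is $db$, and $(db)_\tau=\delta(b_\tau)$.

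\block\label{cone} The local complex can be contracted below its top degree, with a bound which does not depend on the number of labels.

\stat{Lemma}{There are homomorphisms $h_o:\Kcal^k\to\Kcal^{k-1}$, indexed by $o\in D_N$, such that $\delta h_o+h_o\delta=1$ in degrees $k<|N|$, and such that $\Av_o\Vert h_of\Vert\leqslant2^m\Vert f\Vert$ in all degrees.}

\begin{Dem}
Fix $o$. For $j\in N$ and $a\in D_J$, put $s_jf(a)=\kappa_j\varepsilon(j,J)f(a,o_j)$ if $j\notin J$, and $s_jf(a)=0$ if $j\in J$. By the rule of signs, $s_j$ anticommutes with $\delta_l$ for $l\neq j$. Hence
\[ \delta s_j+s_j\delta=\delta_js_j+s_j\delta_j=1-Q_j, \]
where $Q_jf(a)=0$ if $j\notin J$, and $Q_jf(a)=f(a)-f(a\setminus j,o_j)$ if $j\in J$. In particular $Q_j$ commutes with $\delta$. Write $N=\{j_1,\dots,j_n\}$ and put
\[ h_o=\sum_{r=1}^ns_{j_r}Q_{j_{r-1}}\cdots Q_{j_1}. \]
Then $\delta h_o+h_o\delta=1-Q_{j_n}\cdots Q_{j_1}$. The last product is zero in degrees $k<n$, since each $J$ of cardinality $k$ misses some $j_r$.

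The $r$-th term of $h_of$, evaluated at $a\in D_J$, is zero if $j_r\in J$. Otherwise it is a signed sum of at most $2^{r-1}$ values $f(a')$ with $a'\in D_{J\cup\{j_r\}}$. In each of them, every label $a'_l$ is either $a_l$ or $o_l$, according to a pattern which does not depend on $a$ or $o$. So $a'$ is uniformly distributed when $(a,o)$ is. Summing over $J$, the $r$-th term has average norm at most $2^{r-1}\Vert f\Vert$, and the bound follows.
\end{Dem}

\block\label{minimal}
\stat{Lemma}{Every $c_0\in C^q$ can be written $c_0=c+db$, where $\Vert c\Vert_1\leqslant\Vert c_0\Vert_1$, $\Vert b\Vert_1\leqslant2^{m+1}\Vert c_0\Vert_1$, and
\[ \Vert c_\tau\Vert\leqslant2^{m+1}\Vert\delta c_\tau\Vert \]
for almost every cell $\tau$ of dimension at most $q$.}

\begin{Dem}
We use Ekeland's principle \cite{Ekeland} in the following form. Let $\Phi$ be a non-negative continuous function on a complete metric space, $v_0$ a point and $\eta>0$. Then there is a point $v$ such that $\Phi(v)+\eta\,\mathrm{dist}(v,v_0)\leqslant\Phi(v_0)$, and $\Phi(v)\leqslant\Phi(w)+\eta\,\mathrm{dist}(v,w)$ for all $w$.

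Apply it to $\Phi(b)=\Vert c_0-db\Vert_1$ on $C^{q-1}$, with $v_0=0$ and $\eta=2^{-m-1}$. We obtain $b$ and $c=c_0-db$ which satisfy the first two bounds, and such that
\begin{equation}\label{ek}
\Vert c\Vert_1\leqslant\Vert c-db'\Vert_1+\eta\Vert b'\Vert_1\qquad\text{for all }b'\in C^{q-1}.
\end{equation}

Fix a type $\theta$ of dimension at most $q$, a point $o\in D_{N(\theta)}$ and a measurable set $B\subset\Omega_\theta$. Let $b'$ be the cochain supported on the types above $\theta$ such that $b'_\tau=h_oc_\tau$ for $\tau\in B$ and $b'_\tau=0$ for $\tau\notin B$. The degree of $c_\tau$ is $q-\dim\theta$, which is less than $|N(\theta)|$ because $q<m$. So \ref{cone} gives $(c-db')_\tau=h_o\delta c_\tau$ for $\tau\in B$, and $c-db'$ agrees with $c$ on all other cells. Inequality \eqref{ek} becomes
\[ \int_B\Vert c_\tau\Vert\,d\tau\leqslant\int_B\big(\Vert h_o\delta c_\tau\Vert+\eta\Vert h_oc_\tau\Vert\big)\,d\tau . \]
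As $B$ is arbitrary, the same inequality holds between the integrands almost everywhere. Averaging it over $o$ gives $\Vert c_\tau\Vert\leqslant2^m\Vert\delta c_\tau\Vert+\frac12\Vert c_\tau\Vert$.
\end{Dem}

\block\label{regular} We can now prove the estimate on which the paper rests.

\stat{Proposition}{Every cocycle $c_0\in C^q$ can be written $c_0=c+db$ with
\[ \Vert c\Vert_1\leqslant\Vert c_0\Vert_1,\qquad\Vert b\Vert_1\leqslant K\Vert c_0\Vert_1,\qquad\Vert c\Vert_4\leqslant K\Vert c\Vert_1 . \]}

\begin{Dem}
Take $c$ and $b$ as in \ref{minimal}. For each type $\theta$ of dimension at most $q$, define a bounded non-negative function on $\Omega_\theta$ by $\rho_\theta(\tau)=\Vert c_\tau\Vert$. Its integral is at most $\Vert c\Vert_1$, and $\rho_\theta=|c|$ when $\dim\theta=q$.

Let $\tau\in\Omega_\theta$ and $a\in D_J$, where $J\subset N(\theta)$ has $q+1-\dim\theta$ elements. Since $dc(\tau_a)=0$, the list \eqref{faces} shows that
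\[ |\delta c_\tau(a)|\leqslant\sum_{i\in S(\theta)}\sum_{e=0,1}\big|c\big((\partial_i^e\tau)_a\big)\big|+\sum_{j\in J}\big|c\big((\tau^{j,a_j})_{a\setminus j}\big)\big| . \]
Average over $a$, sum over $J$, and use \ref{minimal}. This gives
\begin{equation}\label{key}
\rho_\theta\leqslant2^{m+1}\Big(\sum_{i\in S(\theta)}\sum_{e=0,1}\rho_{\theta[i\to e]}\circ\partial_i^e+\sum_{j\in N(\theta)}P_j'\,\rho_{\theta[j\to1-\theta_j]}\Big),
\end{equation}
where $P'_j$ is $P_j$ if $\theta_j=0$ and $P_j^*$ if $\theta_j=1$, acting on the variable $x$.

Let $r_k$ be the maximum of $\Vert\rho_\theta\Vert_4$ over the types of dimension $k$, and put $r_{-1}=0$. These numbers are finite. If $\dim\theta=k$, then $E\rho_\theta$ is a non-negative function on the finite set $D_{S(\theta)}$ with average at most $\Vert c\Vert_1$, so it is bounded by $K\Vert c\Vert_1$. Applying \ref{expanding} for each value of the labels, we get
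\[ \Vert P'_j\rho_\theta\Vert_4\leqslant\frac{2^{-m-2}}{m}\,r_k+K\Vert c\Vert_1 . \]
The face maps preserve the measures, so taking $L^4$-norms in \eqref{key} yields
\[ r_k\leqslant2^{m+2}m\,r_{k-1}+\tfrac12r_k+K\Vert c\Vert_1\qquad(0\leqslant k\leqslant q). \]
By induction on $k$ we obtain $r_q\leqslant K\Vert c\Vert_1$, which is the required bound.
\end{Dem}

\section{Small cocycles and the comparison theorem}
\label{S4}

\block\label{hilbert} We keep the assumptions of \ref{setting}. For square integrable real cochains, the spectral gap can be used directly.

\stat{Lemma}{Every $u\in C^q(L^2(X,\R))$ can be written $u=z+dv+w$, where $z$ is a constant real cocycle and
\[ \Vert z\Vert_2+\Vert v\Vert_2\leqslant K\Vert u\Vert_2,\qquad\Vert w\Vert_2\leqslant K\Vert du\Vert_2 . \]}

\begin{Dem}
The complex is the orthogonal sum of $C^*(\R)$ and $C^*(L^2_0)$, where $L^2_0$ consists of the functions of mean zero, so we treat these two cases separately. The first complex is finite dimensional. There we let $z$ be the orthogonal projection of $u$ on the cocycles, and take $v=0$.

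On $C^*(L^2_0)$, let $\Delta=dd^*+d^*d$. For $i\neq j$ the operator $d_i$ anticommutes with $d_j$ and with $d_j^*$, because $\Gamma_i$ and $\Gamma_j$ commute. Hence $\Delta=\sum_i(d_id_i^*+d_i^*d_i)$. For $f_0,f_1\in L^2_0$, the bound of \ref{expanding} gives
\[ \Av_a\Vert f_1\circ g_{i,a}-f_0\Vert^2=\Vert f_0\Vert^2+\Vert f_1\Vert^2-2\langle P_if_1,f_0\rangle\geqslant\tfrac12\big(\Vert f_0\Vert^2+\Vert f_1\Vert^2\big). \]
So $\Vert d_iu\Vert_2^2\geqslant\frac12\sum_{\theta:\,\theta_i\neq*}\Vert u_\theta\Vert_2^2$. As $q<m$, each type of dimension $q$ has a letter which is not a star. Therefore $\Delta\geqslant\frac12$ in degree $q$.

Put $z=0$, $v=d^*\Delta^{-1}u$ and $w=d^*d\Delta^{-1}u$. Then $u=dv+w$ and $\Vert v\Vert_2\leqslant K\Vert u\Vert_2$. Moreover $d^*w=0$ and $dw=du$, so $\frac12\Vert w\Vert_2^2\leqslant\langle\Delta w,w\rangle=\Vert du\Vert_2^2$.
\end{Dem}

\block\label{small}
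\stat{Proposition}{There is $\epsilon_0>0$ such that every cocycle $c_0\in C^q$ with $\Vert c_0\Vert_1<\epsilon_0$ is the sum of a constant cocycle and a coboundary.}

\begin{Dem}
Put $\epsilon=\Vert c_0\Vert_1$, and write $c_0=c+db$ as in \ref{regular}.

If $A$ is countable, $|c|$ only takes the values $0$ and $1$. So $\Vert c\Vert_1=\Vert c\Vert_4^4\leqslant K\Vert c\Vert_1^4$. Since $\Vert c\Vert_1\leqslant\epsilon$, this forces $c=0$ when $\epsilon$ is small.

Let now $A=\T$, and let $u$ be the lift of $c$ with values in $(-\frac12,\frac12]$. Then $|u|=|c|$, so both $\Vert u\Vert_2$ and $\Vert u\Vert_4$ are at most $K\epsilon$. The cochain $du$ takes integer values, because $dc=0$. Consequently
\[ \Vert du\Vert_2^2\leqslant\Vert du\Vert_4^4\leqslant K\epsilon^4 . \]
Write $u=z+dv+w$ as in \ref{hilbert}, so that $\Vert w\Vert_2\leqslant K\epsilon^2$, and reduce modulo $\Z$. We obtain
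\[ c_0=z_0+db_0+c_1,\qquad\Vert z_0\Vert_1+\Vert b_0\Vert_1\leqslant K\epsilon,\qquad\Vert c_1\Vert_1\leqslant K\epsilon^2, \]
where $z_0$ is a constant cocycle. In particular $c_1$ is again a cocycle.

If $\epsilon_0$ is small enough, then $\Vert c_1\Vert_1\leqslant\epsilon/2$, and the construction can be repeated indefinitely. It produces $c_n=z_n+db_n+c_{n+1}$ with $\Vert c_n\Vert_1\leqslant2^{-n}\epsilon$ and $\Vert z_n\Vert_1+\Vert b_n\Vert_1\leqslant K2^{-n}\epsilon$. The two series converge, their first sum $\sum z_n$ is a constant cocycle, and $c_0=\sum z_n+d\big(\sum b_n\big)$.
\end{Dem}

\block\label{vanish} We now let the Bernoulli shift vary. Recall that $G=F_1\times\dots\times F_m$ is the group of \ref{cplx}.

\stat{Proposition}{If the families $(g_{i,a})$ are expanding, then $H^q(G,W(X,A))=0$ for all $q<m$, all Bernoulli shifts $X$ of $\Gamma$ and all coefficient groups $A$.}

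\begin{Dem}
By \ref{coef} we may assume that $A$ is countable or equal to $\T$. We argue by induction on $q$, for all Bernoulli shifts at once, so that lemma \ref{descent} applies in degree $q$.

Let $\xi\in H^q(G,W(X,A))$. It is represented by a cochain $c\in C^q(L(X,A))$ such that $dc$ is constant. Consider the Bernoulli shift $Z=X\times X\times[0,1]^\Gamma$. For $t\in[0,1]$ define $\pi_t:Z\to X$ by
\[ \pi_t(x,y,u)_h=\begin{cases}y_h&\text{if }u_h<t,\\ x_h&\text{otherwise.}\end{cases} \]
These maps are equivariant and preserve the measures.

If $f\in L(X,A)$ depends on $n$ coordinates only, then $f\circ\pi_t$ and $f\circ\pi_s$ agree outside a set of measure at most $n|t-s|$. Such functions are dense for $\Vert\cdot\Vert_1$. It follows that $t\mapsto\pi_t^*c$ is a continuous path in $C^q(L(Z,A))$.

Since $dc$ is constant, $\pi_t^*c-\pi_s^*c$ is a cocycle of $C^q(L(Z,A))$. When $s$ is close to $t$, proposition \ref{small}, applied to $Z$, shows that it is the sum of a constant and a coboundary. So the class $\pi_t^*\xi\in H^q(G,W(Z,A))$ is a locally constant function of $t$, and $\pi_0^*\xi=\pi_1^*\xi$.

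This means that $p_1^*\xi-p_2^*\xi$ becomes zero when it is pulled back from $X\times X$ to $Z$. By the first part of \ref{descent} it is already zero on $X\times X$, and by the second part $\xi=0$.
\end{Dem}

\block\label{main}
\stat{Theorem}{Let $\Gamma$ be a countable group with a normal subgroup which is a direct product of $m\geqslant1$ non-amenable groups. Then $\Gamma$ is $(m-1)$-rigid. In particular, if $R$ is the orbit relation of a non-trivial Bernoulli shift of $\Gamma$ and $A$ is a second countable locally compact abelian group, the comparison map
\[ H^q(\Gamma,A)\longrightarrow H^q(R,A) \]
is bijective for $q<m$ and injective for $q=m$.}

\begin{Dem}
By \ref{perm} we may assume that $\Gamma=\Gamma_1\times\dots\times\Gamma_m$, with each $\Gamma_i$ non-amenable. Choose expanding families, using \ref{expanding}. For each non-empty $I\subset\{1,\dots,m\}$, the families indexed by $I$ are still expanding, since $\lambda_m\leqslant\lambda_{|I|}$. So \ref{vanish} gives
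\[ H^q\Big(\prod_{i\in I}F_i,\,W(X,A)\Big)=0\qquad\text{for }q<|I| . \]
By \ref{free}, $\Gamma$ is $(m-1)$-rigid. The last assertion follows from \ref{defrigid}.
\end{Dem}

\block\label{sharp} The range of degrees cannot be improved.

\stat{Proposition}{Let $F$ be the free group of rank three, $\Gamma=F^m$, and $R$ the orbit relation of a non-trivial Bernoulli shift $X$ of $\Gamma$. For every coefficient group $A\neq0$, the comparison map is not surjective in degree $m$.}

\begin{Dem}
Put $W=W(X,A)$ and $V_k=H^k(F^k,W)$, where $F^k$ is the product of the first $k$ factors. The groups $H^q(F^k,W)$ vanish for $q<k$ by \ref{main}, and for $q>k$ because $F^k$ has cohomological dimension $k$. So if $k<m$ and $Q$ is a subgroup of the next factor, then
\[ H^{k+j}(F^k\times Q,W)=H^j(Q,V_k). \]
Let $e_1,e_2,e_3$ be a basis of that factor. Taking $Q=\langle e_1,e_2\rangle$ and $j=0$, theorem \ref{main} shows that no non-zero element of $V_k$ is fixed by both $e_1$ and $e_2$. Taking $Q=F$ and $j=1$, we find
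\[ V_{k+1}=V_k^3\big/\{(e_1v-v,\ e_2v-v,\ e_3v-v):v\in V_k\}. \]
Hence $w\mapsto(0,0,w)$ embeds $V_k$ into $V_{k+1}$. Since $V_0=W\neq0$, we get $V_m\neq0$. Finally $H^{m+1}(\Gamma,A)=0$, so $V_m$ is the cokernel of the comparison map.
\end{Dem}

\section{Examples}
\label{S5}

In this section $R$ is always the orbit relation of a non-trivial Bernoulli shift of the group $\Gamma$ under discussion. Recall that $H^q(\Gamma,\T)=\mathrm{Hom}(H_q(\Gamma,\Z),\T)$.

\block Let $\Gamma$ be the product of three free groups of rank two. Then $H_2(\Gamma,\Z)=\Z^{12}$, and so $H^2(R,\T)=\T^{12}$. By \cite{FM}, every Cartan inclusion with relation $R$ is therefore of the form $L^\infty(X)\subset L^\infty(X)\rtimes_\omega\Gamma$ for a scalar $2$-cocycle $\omega$ of the group.

\block Let $\mathrm{St}_5(\Z)$ be the Steinberg group. It is the universal central extension of $\SL_5(\Z)$, with kernel $\Z/2$ \cite[\S5 and \S10]{Milnor}. So it has property (T), and its first two homology groups vanish. The same is true of its cube, to which theorem \ref{main} applies with $m=3$.

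\stat{Corollary}{For the Kazhdan group $\Gamma=\mathrm{St}_5(\Z)^3$ one has $H^1(R,\T)=H^2(R,\T)=0$. Up to isomorphism, there is only one Cartan inclusion with relation $R$.}

This relation is not treeable \cite{AS}. Thus the vanishing of $H^2(R,\T)$ does not characterize treeable relations. This does not decide Popa's speculation, recalled in \cite{CGMT}, that the treeable groups are those for which \emph{all} cocycle actions on II$_1$ factors can be untwisted \cite{Popa21}.

\block We next treat a lattice in a simple Lie group.

\stat{Theorem}{For $N\geqslant18$, the group $\Gamma=\SL_N(\Z)$ is $2$-rigid. In particular $H^2(R,\T)=\Z/2$.}

\begin{Dem}
For a partition $\pi$ of $\{1,\dots,N\}$, let $H_\pi=\prod_{B\in\pi}\SL(\Z^B)$ be the corresponding block diagonal subgroup. Let $\Pi$ be the set of partitions into three blocks of sizes $4$, $4$ and $N-8$. Let $Y$ be the nerve of the covering of $\Gamma$ by the left cosets of the $H_\pi$, for $\pi\in\Pi$. By \cite[Theorem 2.4]{AH}, $Y$ is connected and simply connected if $\Gamma$ is the free product of these subgroups amalgamated along their pairwise intersections.

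Let $\widetilde\Gamma$ be this amalgam. Each elementary matrix $e_{ij}$ belongs to some $H_\pi$, and so defines an element of $\widetilde\Gamma$ which does not depend on $\pi$. These elements generate $\widetilde\Gamma$. The group $\Gamma$ has a presentation on the $e_{ij}$ in which each relation involves at most four indices \cite[Corollary 10.3]{Milnor}. Any four indices lie in a block of some $\pi\in\Pi$, so the relations hold in $\widetilde\Gamma$. This gives a surjective section of $\widetilde\Gamma\to\Gamma$, which is therefore an isomorphism.

The stabilizer of a $p$-simplex of $Y$ fixes it pointwise, and is conjugate to an intersection of $p+1$ of the groups $H_\pi$. Such an intersection contains $H_{\pi'}$ as a normal subgroup, where $\pi'$ is the common refinement of the partitions. For $p\leqslant1$, each of the three blocks of the first partition is cut into at most three pieces, so $\pi'$ has at least three blocks which are not singletons. For $p=2$, a block of size $N-8\geqslant10$ is cut into at most nine pieces, so $\pi'$ has at least one such block.

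Since $\SL_k(\Z)$ is non-amenable for $k\geqslant2$, theorem \ref{main} shows that the stabilizers of vertices and edges are $2$-rigid, and that those of triangles are $0$-rigid. By \ref{perm}, $\Gamma$ is $2$-rigid. Finally $H_2(\SL_N(\Z),\Z)=\Z/2$ by \cite{Milnor}.
\end{Dem}

\block The stable group $\Gamma=\bigcup_N\SL_N(\Z)$ is $n$-rigid for every $n$, so that $H^*(R,A)=H^*(\Gamma,A)$ in all degrees. To see this, let $\Lambda$ be the block diagonal subgroup $\bigoplus_{j\geqslant1}\SL_2(\Z)$. Let $Y$ be the contractible complex whose $p$-cells are the $(p+1)$-tuples of points of $\Gamma/\Lambda$. The stabilizer of a cell is an intersection of finitely many conjugates of $\Lambda$. Each element of $\Gamma$ commutes with all but finitely many factors of $\Lambda$, so this intersection contains $\bigoplus_{j\geqslant j_0}\SL_2(\Z)$ as a normal subgroup for large $j_0$. By \ref{main} it is $n$-rigid for every $n$, and \ref{perm} applies.

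\block Our last example shows that the theorem of Kan and Thurston has a measured version.

\stat{Theorem}{For every countable connected CW complex $Y$ there is an ergodic probability measure preserving equivalence relation $R$ with infinite classes such that
\[ H^q(R,A)\simeq H^q(Y,A) \]
for all $q$ and all coefficient groups $A$.}

\begin{Dem}
By \cite{KT}, there is a group $\Lambda$ with the same integral homology as $Y$. We may take $\Lambda$ countable. Indeed, homology commutes with directed unions. So we can start from a countable subgroup whose homology surjects onto that of $\Lambda$, and enlarge it countably many times, each time killing the kernel of the previous map.

Let $H$ be Higman's four-generator group, which is acyclic and contains a free group of rank two (see \cite{BDH}). Put
\[ \Gamma=\Lambda\times\bigoplus_{j\geqslant1}H . \]
By the K\"unneth formula $\Gamma$ has the same integral homology as $Y$, hence the same cohomology with coefficients in $A$. For every $m$ it has a normal subgroup isomorphic to $H^m$, and theorem \ref{main} concludes the proof.
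\end{Dem}

\medskip
Taking for $Y$ a Moore space, we see that every compact metrizable abelian group is isomorphic to $H^2(R,\T)$ for some ergodic relation $R$. Taking a point, we obtain an ergodic relation of type II$_1$ such that $H^q(R,A)=0$ for all $q\geqslant1$ and all coefficient groups $A$.

\begin{thebibliography}{99}

\bibitem{AH} H. Abels and S. Holz. Higher generation by subgroups. \emph{J. Algebra} 160, 1993.

\bibitem{AS} S. Adams and R. Spatzier. Kazhdan groups, cocycles and trees. \emph{Amer. J. Math.} 112, 1990.

\bibitem{BFS} U. Bader, A. Furman and R. Sauer. Weak notions of normality and vanishing up to rank in $L^2$-cohomology. \emph{Int. Math. Res. Not.}, 2014.

\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller. The topology of discrete groups. \emph{J. Pure Appl. Algebra} 16, 1980.

\bibitem{Brown} K. S. Brown. \emph{Cohomology of groups}. Springer, 1982.

\bibitem{CGMT} C. T. Conley, D. Gaboriau, A. S. Marks and R. D. Tucker-Drob. One-ended spanning subforests and treeability of groups. arXiv:2104.07431, version of March 2026.

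\bibitem{DLV} I. Dinur, T.-C. Lin and T. Vidick. Expansion of high-dimensional cubical complexes with application to quantum locally testable codes. \emph{Proceedings of FOCS}, 2024.

\bibitem{Ekeland} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47, 1974.

\bibitem{EK} S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. \emph{Proceedings of STOC}, 2016.

\bibitem{FM} J. Feldman and C. C. Moore. Ergodic equivalence relations, cohomology, and von Neumann algebras, I and II. \emph{Trans. Amer. Math. Soc.} 234, 1977.

\bibitem{GT} L. Gohla and A. Thom. High-dimensional expansion and soficity of groups. arXiv preprint, 2024.

\bibitem{Gromov} M. Gromov. Singularities, expanders and topology of maps. Part 2. \emph{Geom. Funct. Anal.} 20, 2010.

\bibitem{Henry} S. Henry. The convolution algebra of an absolutely locally compact topos. arXiv preprint, January 2017.

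\bibitem{Jiang} Y. Jiang. A remark on $\T$-valued cohomology groups of algebraic group actions. \emph{J. Funct. Anal.} 271, 2016.

\bibitem{KT} D. M. Kan and W. P. Thurston. Every connected space has the homology of a $K(\pi,1)$. \emph{Topology} 15, 1976.

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. \emph{Geom. Funct. Anal.} 26, 2016.

\bibitem{Kesten} H. Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7, 1959.

\bibitem{Kida} Y. Kida. Splitting in orbit equivalence, treeable groups, and the Haagerup property. arXiv preprint, 2014.

\bibitem{Milnor} J. Milnor. \emph{Introduction to algebraic $K$-theory}. Princeton University Press, 1971.

\bibitem{Popa07} S. Popa. Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups. \emph{Invent. Math.} 170, 2007.

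\bibitem{Popa08} S. Popa. On the superrigidity of malleable actions with spectral gap. \emph{J. Amer. Math. Soc.} 21, 2008.

\bibitem{Popa21} S. Popa. On the vanishing cohomology problem for cocycle actions of groups on II$_1$ factors. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.

\bibitem{PS} S. Popa and R. Sasyk. On the cohomology of Bernoulli actions. \emph{Ergodic Theory Dynam. Systems} 27, 2007.

\bibitem{Steinberg} B. Steinberg. Modules over \'etale groupoid algebras as sheaves. \emph{J. Aust. Math. Soc.} 97, 2014.

\end{thebibliography}

\end{document}
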